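\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\X}{\mathbb X}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\f}{\mathbf f}
\newcommand{\h}{\mathbf h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
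\DeclareMathOperator{\diag}{diag}

\title[Rallis inner product formula]{The Rallis Inner Product Formula\\ for Tensor Product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau$ be a cuspidal representation of $\GL_k$ of symplectic type. Fourier coefficients of the residual representations attached to $\tau$ define a theta correspondence for symplectic and even orthogonal groups. For every even $k$ we prove a Rallis inner product formula for this correspondence, as proposed by Ginzburg and Soudry. At a first occurrence below the stable range, the inner product of two lifts of $\pi$ is a value of $L(s,\pi\times\tau)$ times local doubling integrals. This gives a nonvanishing criterion, which in equal rank involves the central value.
\end{abstract}
\maketitle

\section{\bf Introduction}

Rallis proposed to decide whether a global theta lift vanishes by expressing its Petersson norm through $L$-values. For the lifts defined by the Weil representation this was achieved in a long series of works, among them \cite{KR, Y}, the last global step being \cite{GQT}. The $L$-function that appears is the standard $L$-function of a classical group twisted by a character. The subject of this paper is the twist by a cuspidal representation of $\GL_k$.

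\subsection{\bf The theta correspondence attached to $\tau$.}
Let $F$ be a number field with adele ring $\A$. Let $\tau$ be a unitary cuspidal representation of $\GL_k(\A)$ such that $L(s,\tau,\wedge^2)$ has a pole at $s=1$. Then $k$ is even, and $\tau$ is self-dual with trivial central character. Let $W$ be a quadratic or symplectic space of even dimension $m$, with isometry group $G(W)$. In the symplectic case we assume that $L(\frac12,\tau)\ne0$.

For even $b$, the split group of the same type in $kb$ variables has a residual representation $\Theta_b$, built from the Speh representation $\Delta_{b/2}=\Delta(\tau,b/2)$. For even $c$, let $V_c$ be the space of dimension $m+kc$ for which $W\oplus V_c$ is split, if there is one. The Fourier coefficient of $\xi\in\Theta_{m+c}$ for the partition $((k-1)^m,1^{m+kc})$ is a function $K(\xi)$ on $[G(W)]\times[G(V_c)]$, where $[G]=G(F)\backslash G(\A)$. For a cuspidal representation $\pi$ of $G(W)$, the lift $\theta_c(\pi)$ is the span of the functions
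\[
\theta(\xi,\varphi)(h)=\int_{[G(W)]}K(\xi)(g,h)\,\overline{\varphi(g)}\,dg,\qquad\varphi\in\pi .
\]
We put $\theta_c(\pi)=0$ if $V_c$ does not exist. These lifts go back to Ginzburg \cite{G1} and are part of Jiang's theory of endoscopy correspondences \cite{J}. For $c\ge0$ they are designed to add $\Delta_c$ to the Arthur parameter. We call $c\ge m$ the stable range.

\subsection{\bf The doubling zeta integral.}
Let $I(s)=\Ind(\Delta_m|\det|^s)$ be induced from the Siegel parabolic of the split group in $2km$ variables. Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK} integrate a Fourier coefficient of the Eisenstein series $E(\Phi_s)$, $\Phi_s\in I(s)$, against two cusp forms in $\pi$. For split $W$, their integral $Z(s,\Phi_s,\varphi_1,\varphi_2)$ represents $L(s+\frac12,\pi\times\tau)$, whether or not $\pi$ is generic.

\subsection{\bf The program of Ginzburg and Soudry.}
In \cite[\S\S1.3--1.4]{GS1}, Ginzburg and Soudry proposed to relate the norm of $\theta(\xi,\varphi)$ to this integral. The classical argument starts from the fact that a product of two theta series is a theta series, and this has no evident analogue for $K(\xi)$. They conjectured a substitute for it, and a Siegel--Weil formula. For $k=2$ and symplectic groups, they regularized the relevant theta integral and identified it with a residue of a non-Siegel Eisenstein series. See \cite{GS3} for related identities on general linear groups.

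For $k=2$ there is also a classical counterpart, with an Ikeda lift as the kernel. There the norm is the subject of Ikeda's conjecture \cite{Ik2}, and the case $m=2$, $c=0$ is Ichino's pullback formula \cite{Ic}.

\subsection{\bf Purpose of this paper.}
{\em We prove the inner product formula for $\theta_c$, for all even $k$ and $m$ and all $c<m$.} This covers the analogues of the first term range ($c<0$), the boundary case ($c=0$) and the second term range ($c>0$).

\subsection{\bf The Main Results.}
The definition of $K(\xi)$ treats the two groups differently. Our first result, proved as Theorem \ref{T:sym}, removes this asymmetry.

\begin{Thm}[{\bf Symmetry}]
The Fourier coefficients for the partitions $((k-1)^{\dim W},1^{\dim V_c})$ and $((k-1)^{\dim V_c},1^{\dim W})$ of the respective residual representations form the same space of functions on $[G(W)]\times[G(V_c)]$.
\end{Thm}

Put $n=(m+c)/2$ and $n'=(m-c)/2$. Let $R=\otimes_vR_v\subset I(c/2)$ be the image of $\Ind(\Delta_n|\det|^{n/2}\otimes\Delta_{n'}|\det|^{n'/2})$ under the standard intertwining operator (\S\ref{SS:R}). It takes the place of the space of Siegel--Weil sections.

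\begin{Thm}[{\bf Rallis inner product formula}]\label{T:rallis}
Let $c<m$ and $\xi_1,\xi_2\in\Theta_{m+c}$. There is a section $\Phi_s\in I(s)$, holomorphic near $c/2$ and with $\Phi_{c/2}\in R$, for which the following holds. Let $\pi$ be any cuspidal representation of $G(W)$ with $\theta_j(\pi)=0$ for $j<c$.

{\rm(i)} The lift $\theta_c(\pi)$ is cuspidal, and for $\varphi_1,\varphi_2\in\pi$,
\[
\langle\theta(\xi_1,\varphi_1),\theta(\xi_2,\varphi_2)\rangle=\Val_{s=c/2}Z(s,\Phi_s,\varphi_1,\varphi_2).
\]

{\rm(ii)} Let $W$ be split, and let all vectors be pure tensors, spherical outside a sufficiently large finite set $S$. Then the inner product equals
\[
\Val_{s=c/2}\Big(C_S(s)\,\frac{L^S(s+\frac12,\pi\times\tau)}{d^S(s)}\prod_{v\in S}Z_v(s,\Phi_{v,s},\varphi_{1,v},\varphi_{2,v})\Big).
\]
Here $\Phi_{v,s}$ depends only on $\xi_{1,v}$ and $\xi_{2,v}$, and $d^S$ is the normalizing factor in \eqref{E:euler}. The function $C_S$ is holomorphic and nonzero at $c/2$, and is independent of $\pi$ and of the vectors.
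\end{Thm}

In the next theorem, $L(s,\pi\times\tau)$ is completed by local factors having the same poles as the local doubling integrals at the point in question. The $Z_v^*$ are the correspondingly normalized integrals (\S\ref{SS:local}).

\begin{Thm}[{\bf Nonvanishing criterion}]\label{T:non}
Let $W$ be split, let $0\le c<m$, and suppose that $\theta_j(\pi)=0$ for $j<c$.

{\rm(i)} Assume that $L(s,\pi\times\tau)$ is holomorphic at $\frac{c+1}2$, which is automatic if $c=0$. Then $\theta_c(\pi)\ne0$ if and only if
\begin{itemize}
\item[(a)] $Z_v^*$ is nonzero on $R_v\otimes\pi_v^\vee\otimes\pi_v$ for every $v$, and
\item[(b)] $L(\frac{c+1}2,\pi\times\tau)\ne0$.
\end{itemize}

{\rm(ii)} Let $c=0$, and let $S$ contain the archimedean and the ramified places. If $I_v(0)$ is irreducible for all $v\in S$ and $L^S(\frac12,\pi\times\tau)\ne0$, then $\theta_0(\pi)\ne0$.
\end{Thm}

For $c=0$, the hypothesis on the lower lifts holds as soon as $\pi_v$ is generic at one place where $\tau_v$ is unramified (Proposition \ref{P:tower}).

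Two local questions are not treated here. We do not compare (a) with the nonvanishing of an abstract local lift. Nor do we compare the poles of the local doubling integrals with those of the Langlands $L$-factors.

The outline of the proof is the one suggested in \cite{GS1}. The main tool is a uniform way of comparing Fourier coefficients of $\Theta_b$ (\S3). It combines the deformation of gradings of Gomez, Gourevitch and Sahi \cite{GGS} with the equations of a slice in the variety $\{B:B^k=0\}$. Up to signs, these equations are
\[
xT=Ty,\qquad TT^*=x^k,\qquad T^*T=y^k,
\]
which for $k=1$ define the moment maps of a dual pair. Their symmetry is akin to the rectangular symmetry of Slodowy slices \cite{HL}. We prove its automorphic form in \S4, and a substitute for the doubling see-saw in \S5. Section 6 follows the unfolding of \cite{KR,GS1}. In \S7 we obtain the first and second term identities by comparing residues of one Eisenstein series, in the spirit of \cite{Ik1}.

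\section{\bf Notation and Preliminaries}

\subsection{\bf Spaces.}
Fix a nontrivial character $\psi$ of $F\backslash\A$, and write $k=2l+2$. Put $\epsilon=1$ in the orthogonal case and $\epsilon=-1$ in the symplectic case. A \emph{space} is a nondegenerate $\epsilon$-symmetric space of even dimension, and $V^-$ is $V$ with the opposite form.

For an isotropic subspace $Y\subset V$, let $P(Y)$ be its stabilizer and $N(Y)$ the unipotent radical. The modulus character is $\delta_Y=|\det|^{\dim V-\dim Y-\epsilon}$. We choose a dual isotropic subspace $Y^*$, and let $Z_Y$ act by $1$ on $Y$, by $-1$ on $Y^*$, and by $0$ on the orthogonal complement. A function is cuspidal if its constant term along $N(Y)$ vanishes for all $Y\neq0$; thus $\mathrm O_{1,1}$ has no cusp forms.

For odd $d$, let $J_d$ have basis $e_i$, $|i|\le(d-1)/2$, with $(e_i,e_j)=(-1)^i\delta_{i,-j}$. Put $J=J_{k-1}$. The \emph{standard pair} of $V_1\otimes J_d\oplus V_2$ is
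\[
\f(w\otimes e_i)=w\otimes e_{i-1},\qquad\h(w\otimes e_i)=2i\,w\otimes e_i,\qquad\f|_{V_2}=\h|_{V_2}=0 .
\]
Let $\fu$ be the sum of the positive eigenspaces of $\operatorname{ad}\h$, and put $U=\exp\fu$ and $\psi_U(u)=\psi(\tr(\f\log u))$. The $(U,\psi_U)$-coefficient of a function $\xi$ restricts to a function $\xi^U$ on $[G(V_1)]\times[G(V_2)]$. A subscript indicates the ambient space when needed.

\subsection{\bf Automorphic forms.}\label{SS:aut}
Representations are smooth and of moderate growth, vectors need not be $K$-finite, and induction is normalized. For Eisenstein series we refer to \cite{MW2,BL}. We use two standard facts. Every smooth vector is a finite sum of convolutions by test functions \cite{DM}. A continuous equivariant map with dense image, into an admissible representation with archimedean components of finite length, is onto \cite{BK}. A map between restricted tensor products is \emph{factorizable} if it is a tensor product of local maps, almost all of which respect the spherical vectors.

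\subsection{\bf Speh representations.}\label{SS:speh}
By \cite{LRS}, there is $\vartheta<\frac12$ such that the exponents of all $\tau_v$ lie in $(-\vartheta,\vartheta)$. The representation $\Delta_r$ of $\GL_{kr}(\A)$ has the following properties.

(S1) Let $\lambda$ be its Fourier coefficient along the unipotent radical of type $(r,\dots,r)$, for the character $\psi(\sum\tr u_{i,i+1})$. Then $\lambda$ is nonzero, factorizable, and invariant under the diagonal $\GL_r(\A)$ \cite{CFGK,CFGoK}.

(S2) Put $d(a)=\diag(1,\dots,1,a^{-1})$ for $a\in\GL_r$. At an unramified place, let $u^0$ be the spherical vector with $\lambda_v(u^0)=1$. If $\omega$ is the spherical function of an unramified representation $\rho$ of $\GL_r(F_v)$, then
\[
\int\lambda_v(d(a)u^0)\,\omega(a)\,|\det a|^{s-lr-1/2}\,da=L(s,\rho\times\tau_v).
\]
This is the formula of \cite{G2} (see also \cite{Ze}), after applying the outer automorphism.

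(S3) Consider the Eisenstein series of $\GL_{k(n+n')}$ induced from $\Delta_n|\det|^{s_1}\otimes\Delta_{n'}|\det|^{s_2}$. It has a simple pole at $s_1-s_2=(n+n')/2$, whose residues form a twist of $\Delta_{n+n'}$. At $s_1-s_2=(n-n')/2$ it is holomorphic, and it vanishes there if $n\le n'$.

For $n\ge n'$, the last assertion is contained in \cite[Theorems 1.1 and 1.2]{GS2}. For $n<n'$ it follows from the functional equation, because the intertwining operator vanishes at this point. Indeed, the two segments are not linked, so the normalized operator is holomorphic \cite[I.6.3]{MW1}. Up to $\varepsilon$-factors, the normalizing factor is $\prod_{i=1}^nL(i-n',\tau\times\tau)/L(i,\tau\times\tau)$, and only its denominator has a pole.

\subsection{\bf Residual representations.}\label{SS:res}
Let $\X$ be split of dimension $kb$, with $b=2n$. The Siegel Eisenstein series attached to $\Delta_n|\det|^s$ and its intertwining operator have a simple pole at $s=n/2$. The residues form an irreducible square-integrable representation $\Theta(\X)=\Theta_b$, which is stable under complex conjugation. Its local components are the Langlands quotients of
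\[
\Ind(\tau_v|\det|^{\lambda_1}\otimes\dots\otimes\tau_v|\det|^{\lambda_n}),\qquad\lambda_i=\tfrac{b+1}2-i .
\]
Its constant term along $N(E)$ vanishes unless $\dim E=kr$ for some $r$, and then it lies in
\begin{equation}\label{E:ct}
\Ind\big(\Delta_r|\det|^{-(b-r)/2}\otimes\Theta(E^\perp/E)\big).
\end{equation}
These facts follow from the formula for the constant term; see \cite{JLZ,GS1}. Composing \eqref{E:ct} with $\lambda$ gives a factorizable surjection
\[
\Lambda_E:\Theta(\X)\to\Theta(E^\perp/E).
\]

\subsection{\bf Theta kernels.}
Call $(V_1,V_2)$ a \emph{pair} if $\X=V_1\otimes J\oplus V_2$ is split of dimension divisible by $2k$. This condition is symmetric in $V_1$ and $V_2$. For $\xi\in\Theta(\X)$ put $K(\xi)=\xi^U$, and let $\cK(V_1,V_2)$ be the space of these functions.

\section{\bf Fourier Coefficients of the Residual Representation}

\subsection{\bf Gradings.}
Let $\Theta=\Theta(\X)$, and let $\g$ be the Lie algebra of $G(\X)$ with the trace form. Let $\h,\f$ belong to an $\mathfrak{sl}_2$-triple in $\g(F)$, with $[\h,\f]=-2\f$. Fix an $\h$-stable complement $\s$ of $[\f,\g]$, so that $\s^\perp$ is a complement of the centralizer $\g^\f$. Consider the variety
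\[
\cS=\{\sigma\in\s:(\f+\sigma)^k=0\}.
\]
Its points are taken in an algebraically closed extension of $F$.

A \emph{grading} is an element $D=\h+Z$, where $Z$ is semisimple with rational eigenvalues, centralizes $\f$ and $\h$, and normalizes $\s$. We write $\g^D_{>t}$, and so on, for sums of eigenspaces of $\operatorname{ad}D$. We call $D$ \emph{regular} if $\g^D_1=0$.

Let $\n$ be the Lie algebra of a unipotent group $N$, and let $\sigma\in\s(F)$ satisfy $\f+\sigma\perp[\n,\n]$. Put
\[
\cF_{\n,\sigma}(\xi)=\int_{[N]}\xi(u)\,\psi(\tr((\f+\sigma)\log u))^{-1}\,du .
\]

\begin{Lem}\label{L:van}
Let $D$ be regular, $\n\supset\g^D_{>1}$ and $\sigma\in\g^D_{>-2}$. Suppose that $\cF_{\n,\sigma}\ne0$ on $\Theta$, or only that $\Theta_v$ has a nonzero functional with the same equivariance at a place where $\tau_v$ is unramified. Then there is $\sigma'\in\cS$ with $\sigma'-\sigma\perp\n$.
\end{Lem}
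\begin{proof}
Write the Satake parameter of $\tau_v$ as $\{\chi_i^{\pm1}:1\le i\le k/2\}$. Comparison of Satake parameters shows that $\Theta_v$ is a subquotient of
\begin{equation}\label{E:IQ}
I_Q(\chi)=\Ind_Q(\chi_1\circ\det\otimes\dots\otimes\chi_{k/2}\circ\det),
\end{equation}
where $Q$ stabilizes a self-dual flag with $k$ steps of equal dimension. By exactness, $I_Q(\chi)$ has such a functional too. By \cite[Theorem 6.9]{BZ}, the character is then trivial on $N\cap Q'$ for some conjugate $Q'$ of $Q$. So there is $B$ in the nilradical of $\operatorname{Lie}Q'$ which lies in $\f+\sigma+\n^\perp$. It satisfies $B^k=0$.

The affine space $\f+\sigma+\n^\perp$ is stable under $N$, and $\n^\perp\subset\g^D_{>-1}$. For $t>-1$, conjugation by an element of $\exp\g^D_{t+2}\subset N$ moves the component of $B$ of degree $t$ into $\s$, without changing the components of lower degree. Doing this for increasing $t$ moves $B$ into $\f+\s$.
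\end{proof}

\subsection{\bf Change of grading.}
Let $D_0,D_1$ be commuting regular gradings. Let $\fa$ be a subalgebra of the centralizer of $\f$ and $\h$, stable under $D_0$ and $D_1$, and contained in $\g^{D_0}_{\ge0}\cap\g^{D_1}_{>0}$. Put $\n_i=\g^{D_i}_{>1}+\fa$.

Let $\sigma\in\s(F)$. Let $\fb$ be zero or, if $D_0=\h$, a subspace of $\s\cap\g^{D_0}_{>-1}\cap\g^{D_1}_{<-1}$ orthogonal to $\fa$. We assume that every $\sigma_1\in\sigma+\fb$ satisfies
\begin{equation}\label{E:adapt}
\sigma_1\in\g^{D_0}_{>-2}\cap\g^{D_1}_{\ge-2},\qquad[\fa,\sigma_1]\subset\g^{D_0}_{>-1}\cap\g^{D_1}_{>-1},\qquad\sigma_1\perp[\fa,\fa].
\end{equation}

\begin{Lem}\label{L:ex}
Suppose that
\begin{equation}\label{E:star}
\sigma'\in\cS,\quad\sigma'-\sigma\perp\n_0\cap\n_1\quad\Longrightarrow\quad\sigma'-\sigma\in\fb+(\n_0+\n_1)^\perp .
\end{equation}
Then for each $\xi\in\Theta$ there is $\xi'\in\Theta$, and for each $\xi'$ there is $\xi$, such that
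\[
\cF_{\n_0,\sigma}(g\xi)=\delta(g)\sum_{\beta\in\fb(F)}\cF_{\n_1,\sigma+\beta}(g\xi')
\]
for all adelic $g$ which centralize $\f,\h,D_0,D_1$ and normalize $\s$. Here $\delta(g)$ is the modulus of $g$ on $\s^\perp\cap\g^{D_0}_{>1}\cap\g^{D_1}_{<1}$. At $g=1$, each term of the sum is a continuous functional of $\xi$, equivariant under $\exp\fa$. The passage between $\xi$ and $\xi'$ is made place by place, and it respects spherical vectors at almost all places.
\end{Lem}

We say that $\xi$ and $\xi'$ \emph{match}.

\begin{proof}
We follow $\g^{D_u}_{>1}+\fa$ along the segment $D_u=(1-u)D_0+uD_1$. This algebra changes only at the finitely many $u\in(0,1)$ where $D_u$ is not regular. Fix such a $u$, grade $\g$ by $D_u$, and let $\n^-$ and $\n^+$ be the algebras just before and just after $u$. Write
\[
\g_1=\g_1^\f\oplus\fx\oplus\fy,\qquad\fx=\g_1\cap\s^\perp\cap\g^{D_0}_{>1},\qquad\fy=\g_1\cap\s^\perp\cap\g^{D_1}_{>1}.
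\]
The form $\tr(\f[\cdot,\cdot])$ on $\g_1$ has radical $\g_1^\f$. The subspaces $\fx$ and $\fy$ are isotropic and in duality. Put $\fc=\g_{>1}+\g_1^\f+\fa$. By \eqref{E:adapt}, each $\f+\sigma+\beta$ is a character of $\fc+\fx$ and of $\fc+\fy$. It vanishes on $\fx$ and on $\fy$.

Expand the coefficients along $\n^-$ over the abelian quotient $(\fc+\fx)/\n^-$. We have $\n_0\cap\n_1\subset\n^-$ and $\fc+\fx\subset\n_0+\n_1$. So Lemma \ref{L:van} and \eqref{E:star} show that only restrictions of elements of $\f+\sigma+\fb(F)$ contribute. The same holds for $\n^+\subset\fc+\fy$. It remains to compare the coefficients $\cF_\fx$ and $\cF_\fy$ along $\fc+\fx$ and $\fc+\fy$ for one such character.

Exchange of roots \cite[Lemma 7.1]{GRS} gives
\[
\cF_\fx(\xi)=\int_{\fx(\A)}\cF_\fy(\exp(X)\xi)\,dX .
\]
Write $\xi=\sum\alpha_i*\xi_i$, with test functions $\alpha_i$ on $\exp(\fy+\g_{\ge2})(\A)$. On this group the character is given by $\f$ alone. Therefore the integral equals $\cF_\fy(\xi')$, where
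\[
\xi'=\sum_i\int_{\fx(\A)}\widehat\alpha_i(X)\exp(X)\xi_i\,dX
\]
and the Fourier transforms $\widehat\alpha_i$ are Schwartz functions independent of $\beta$. The same computation applies to $\cF_\fy\circ g$, and produces the modulus of $g$ on $\fx$. It is symmetric in $\fx$ and $\fy$, and it is local.

If $D_0=\h$, then $\n^+=\fc+\fy$ at every step. In that case each term is obtained from $\cF_{\n_1,\sigma+\beta}$ by the successive integrals over $\fx(\A)$, which preserve continuity and equivariance under $\exp\fa$.
\end{proof}

\subsection{\bf Blocks of size $k$.}
The next lemma removes Jordan blocks of the maximal size.

\begin{Lem}\label{L:rem}
Let $D\in\g(F)$ be semisimple with even integral eigenvalues on $\X$, and let $A\in\g^D_{-2}(F)$. Let $\X=\X_1\oplus\X_2$ be an orthogonal decomposition stable under $A$ and $D$. Suppose that all Jordan blocks of $A$ on $\X_1$ have size $k$, and that $(A,D)$ is the standard pair of $\X_2=V_1\otimes J\oplus V_2$. Then, for a maximal isotropic $E\subset\X_1$ and matching $\xi,\xi'$, the coefficient of $g\xi$ along $\g^D_{\ge2}$ with character $A$ is
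\[
K(\Lambda_E\xi')(g|_{\X_2}).
\]
Here $g$ lies in any product of isometry groups which centralizes $D$ and the $\mathfrak{sl}_2$-triple of $A$ chosen below.
\end{Lem}
\begin{proof}
Choose a triple $(\mathbf e,\h,\f)$ with $\f=A$, compatible with $D$ and with the decomposition, and with $\h=D$ on $\X_2$. Take $\s=\g^{\mathbf e}$.

We claim that $\cS$ lies in the Lie algebra of $G(\X_2)$. Given $\sigma\in\cS$, let $\sigma_0$ be the part of lowest $\h$-degree among its components outside $\operatorname{End}(\X_2)$. The term of lowest degree in $(A+\sigma)^k=0$ outside $\operatorname{End}(\X_2)$ gives $\sum_iA^i\sigma_0A^{k-1-i}=0$. Thus $\sigma_0$ defines extensions of $F[t]/(t^k)$-modules in which one of the two modules is $\X_1$. This module is free, hence projective and injective. So $\sigma_0$ lies in the image of $\operatorname{ad}A$. Since it also commutes with $\mathbf e$, it is zero.

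The element $D-\h$ has odd eigenvalues on $\X_1$. Let $E$ be the sum of its positive eigenspaces. Apply Lemma \ref{L:ex} with $\sigma$, $\fa$ and $\fb$ zero, $D_0=D$ and $D_1=\h+zZ_E$, where $z$ is a large odd integer. The claim gives \eqref{E:star}. The resulting coefficient is the constant term along $N(E)$, followed by $\lambda$ on $\GL(E)$ and by the $U$-coefficient on $G(\X_2)$. Finally, $g$ acts on $E$ through the diagonal subgroup in (S1).
\end{proof}

\subsection{\bf The slice of a pair.}\label{SS:slice}
From now on $(\f,\h)$ is the standard pair of $\X=V_1\otimes J\oplus V_2$. For $1\le p\le k-1$, let $E_p\in\operatorname{End}(J)$ be the average of the elementary maps $e_{-i}\mapsto e_j$ with $i,j\ge0$, $i+j=p-1$ and $|i-j|\le1$. We take for $\s$ the space of elements with the following components:
\begin{itemize}
\item $x_p\otimes E_p$, where $x_p\in\operatorname{End}(V_1)$ and $x_p^*=(-1)^px_p$, of $\h$-degree $2p-2$;
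\item $y\in\operatorname{Lie}G(V_2)$, of $\h$-degree $0$;
\item $T:V_2\to V_1$, acting by $v\mapsto Tv\otimes e_l$ and $w\otimes e_{-l}\mapsto T'w$ with $T'=-(-1)^lT^*$, of $\h$-degree $k-2$.
\end{itemize}
The trace form pairs $\s$ perfectly with $\g^\f$, so $\s$ is a complement of $[\f,\g]$. Put $x=x_1$. As a linear form on the Lie algebra of $G(V_1)\times G(V_2)$, an element of $\s$ is $(x,y)$.

\begin{Lem}
The variety $\cS$ is defined by
\begin{equation}\label{E:slice}
x_p=-(-x)^p,\qquad xT=-Ty,\qquad TT^*=(-1)^lx^k,\qquad T^*T=(-1)^ly^k .
\end{equation}
\end{Lem}
\begin{proof}
Put $t=\f+\sigma$ and $[w]=w\otimes e_l$. Then $\X=V_2\oplus\bigoplus_{q=0}^{k-2}t^q[V_1]$, and
\begin{equation}\label{E:mod}
tv=yv+[Tv],\qquad t^{k-1}[w]=T'w+\sum_{p=1}^{k-1}t^{k-1-p}[x_pw].
\end{equation}
Multiply the second relation by $t$ and reduce. One finds that $t^k$ kills $[V_1]$ exactly when $x_{p+1}=-x_px$ for $p\le k-2$, $x_{k-1}x=-TT'$ and $T'x=-yT'$. Given these, $t^kv=y^kv+T'Tv$.
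\end{proof}

\section{\bf Constant Terms and Symmetry}

\subsection{\bf Constant terms of the kernel.}
Let $(V_1,V_2)$ be a pair, put $n_i=\dim V_i$, and let $Y\subset V_1$ be isotropic. Write $\Delta'_j$ for the space of functions on $[\GL_{kj}]$ obtained from $\Delta_{(k-1)j}$ by taking the coefficient for the partition $((k-1)^{kj})$.

\begin{Prop}\label{P:ct}
The constant term of $K(\xi)$ along $N(Y)$, evaluated at the identity, is $\sum_L\ell_L(\xi)$, where $L$ runs over $\Hom(Y,V_2)$. The $\ell_L$ are continuous $N(Y)(\A)$-invariant functionals, permuted by $\GL(Y)(F)\times G(V_2)(F)$.

{\rm(i)} $\ell_L=0$ unless $X=L(Y)$ is isotropic, and then $\ell_L$ is $N(X)(\A)$-invariant.

{\rm(ii)} Let $Y_0=\ker L$ have dimension $r_0>0$. Then $\ell_L=0$ unless $r_0=kj$ for some $j$. The functional $\ell_L$ is $N(Y_0)(\A)$-invariant. The functions $a\mapsto\ell_L(a\xi)$ on $\GL(Y_0)(\A)$ lie in
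\[
\delta_{Y_0}^{1/2}\,|\det|^{(n_2-n_1+r_0)/2k}\cdot\Delta_j',
\]
and they fill this space if $V_2=0$ and $Y=Y^\perp$. If $L=0$, the functions $g\mapsto\ell_0(g\xi)$ on $G(Y^\perp/Y)\times G(V_2)$ lie in $\cK(Y^\perp/Y,V_2)$.

{\rm(iii)} Let $Y=Y^\perp$ have dimension $r$, let $L$ be injective, and write $n_2=2r+kb'$. Identify $Y$ with $X$ by $L$, and put $E=Y\otimes J\oplus X$. For $a\in\GL(Y)$, $a'\in\GL(X)$, $g'\in G(X^\perp/X)$ and matching $\xi,\xi''$,
\[
\ell_L((a,a'g')\xi)=\delta_Y^{1/2}(a)\,\delta_X^{1/2}(a')\,|\det(a'^{-1}a)|^{b'/2-lr}\,\Lambda_E\big(d(a'^{-1}a)\xi''\big)(g').
\]
\end{Prop}
\begin{proof}
Apply Lemma \ref{L:ex} with $D_0=\h$ and $D_1=\h+(k-1+\eta)Z_Y$, for a small rational $\eta>0$. Take $\fa=\operatorname{Lie}N(Y)$ and $\sigma=0$, and let $\fb$ consist of the components $L=T^*|_Y$, which have $D_1$-degree $-1-\eta$. A point of $\cS$ orthogonal to $\fa$ has $xY\subset Y$. By \eqref{E:slice}, all its components outside $\fb$ then have degree $\ge0$ for both gradings. So \eqref{E:star} holds, and we put $\ell_L(\xi)=\cF_{\n_1,L}(\xi')$.

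For a point of $\cS$ with $xY\subset Y$ and $T^*|_Y=L$, the equations \eqref{E:slice} give
\[
(Lw,Lw')=\pm(x^kw,w')=0,\qquad yX\subset X,\qquad xY_0\subset Y_0 .
\]
The first relation and Lemma \ref{L:van} show that $\ell_L=0$ unless $X$ is isotropic. Next, expand $\cF_{\n_1,L}$ along $N(X)$, in two abelian steps, or along $N(Y_0)\cap\GL(Y)$. The other two relations and Lemma \ref{L:van} leave only the trivial character. This proves (i) and the invariance in (ii).

For (ii), apply Lemma \ref{L:ex} again, from $D_1$ to $D_1+zZ_{Y_0}$ with $z$ large, taking $\sigma=L$ and $\fa=\fb=0$. Condition \eqref{E:star} holds because the points above have no component of negative $Z_{Y_0}$-weight. The new coefficient is the constant term along $N(Y_0\otimes J)$, followed by a coefficient on each factor of the Levi subgroup. On the first factor it is the coefficient defining $\Delta'_j$. On the second it is the $U$-coefficient if $L=0$.

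In view of \eqref{E:ct}, only the power of $|\det|$ remains to be found. Put $\nu=\dim\X-(k-1)r_0$. By \eqref{E:ct}, the constant term contributes the exponent $(k-1)(\frac{\nu-\epsilon}2-\frac\nu{2k})$. The two factors $\delta$ multiply to the modulus of $\GL(Y_0)$ on the part of $\fu$ of negative $Z_{Y_0}$-weight. This modulus is $|\det|^{-l(\nu-\epsilon)}$. The total exponent is $\frac\nu{2k}-\frac\epsilon2$, as asserted.

For (iii), go instead from $D_1$ to $\h+zZ_Y+(z-k)Z_X$, with $z$ large and even. Now $L$ has degree $-2$, and \eqref{E:star} follows from $xY\subset Y$ and $yX\subset X$. The new coefficient is $\Lambda_E$. The factors $\delta$ multiply to $|\det a|^{-l(\nu-\epsilon)}$, where now $\nu=\dim\X-(k-1)r$. The pair $(a,a')$ acts on $E$ by $\diag(a,\dots,a,a')$. The formula follows from \eqref{E:ct} and (S1).
\end{proof}

\subsection{\bf A multiplicity lemma.}
The following lemma will identify a copy of $\Theta_b$ in $L^2$ with $\Theta_b$ itself.

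\begin{Lem}\label{L:mult}
Suppose that $\Theta_b$ embeds, as an abstract representation, in
\[
\Ind(\tau|\det|^{-\lambda_1}\otimes\dots\otimes\tau|\det|^{-\lambda_i}\otimes\rho),
\]
where $\rho$ is an irreducible cuspidal representation of the group in $k(b-2i)$ variables. Then $b=2i$.
\end{Lem}
\begin{proof}
Suppose that $b_0=b-2i\ge2$. We first show that $\rho\cong\Theta_{b_0}$; we may assume $i>0$. Embed $\rho_v$ in the dual of a standard module, with largest Langlands exponent $\mu$. This embeds $\Theta_{b,v}$ in a representation induced from essentially tempered data. The exponents of such an embedding are dominated by the Langlands exponents of $\Theta_{b,v}$ \cite[Chapters IV, XI]{BW}. Hence $\mu\le\lambda_{i+1}+\vartheta<\lambda_i-\vartheta$. So the induced representation is itself dual to a standard module. Uniqueness of Langlands data gives $\rho_v\cong\Theta_{b_0,v}$.

Put $s_0=(b_0-1)/2$, so that $\rho\subset\Ind(\tau|\det|^{-s_0}\otimes\Theta_{b_0-2})$. The intertwining operator $M(s)$ on $\Ind(\tau|\det|^s\otimes\rho)$ factors as $M''(s)M'(s)$. Here $M'$ moves $\tau|\det|^s$ past $\tau|\det|^{-s_0}$ and then changes $s$ to $-s$. The factor $M''$ is the global operator of $\GL_{2k}$ at $s-s_0$, so it is invertible at $s_0$. Outside a finite set $S$, the operator $M'$ acts on spherical vectors by
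\[
\frac{L^S(s-s_0+1,\tau\times\tau)}{L^S(s+s_0+1,\tau\times\tau)}\cdot\frac{L^S(2s,\tau,\wedge^2)}{L^S(2s+1,\tau,\wedge^2)},
\]
multiplied by $L^S(s,\tau)/L^S(s+1,\tau)$ if $\epsilon=-1$. For $v\in S$, the operator $M'_v$ is an integral over a closed subgroup of the opposite unipotent radical. It is therefore nonzero at $s_0$ on a suitable section supported in the open cell.

Thus $M(s)$ has a pole at $s_0$, of order at least two if $b_0=2$. Since $\rho$ is cuspidal, the pole is simple and the residues of the Eisenstein series are square-integrable \cite[IV.3]{MW2}. So $b_0\ge4$. Moreover, at almost every place there is a unitary representation whose Satake parameter is that of $\Theta_{b_0,v}$ together with those of $\tau_v|\det|^{\pm s_0}$.

By \cite{MT}, the real exponents of an unramified unitary representation form a union of strings $\{\alpha-j,\alpha-j+1,\dots,\alpha+j\}$ with $|\alpha|<1$. So for $t\ge1$ the exponent $t-1$ occurs at least as often as $t$. But if $e\ge0$ is an exponent of $\tau_v$, then $s_0+e$ occurs twice as often as $s_0+e-1$. This is a contradiction.
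\end{proof}

\subsection{\bf The symmetry theorem.}

\begin{Thm}\label{T:sym}
{\rm(i)} If $\V$ is split of dimension $kb$ with $b$ even, then $K$ is a factorizable surjection $\Theta(\V\otimes J)\to\Theta(\V)$.

{\rm(ii)} For every pair $(W,V)$, interchanging the variables identifies $\cK(W,V)$ with $\cK(V,W)$. The vectors which give the same function correspond place by place.
\end{Thm}
\begin{proof}
Put $\Theta'=\cK(\V,0)$, a space of functions on $[G(\V)]$.

\emph{Step 1: Fourier coefficients of $\Theta'$.} Let $Z,x\in\operatorname{Lie}G(\V)$, where $Z$ is semisimple with even integral eigenvalues, $[Z,x]=-2x$ and $x^k=0$. Let $\fa$ be the positive part of $\operatorname{ad}Z$. Let $\sigma\in\cS$ be the point with coordinate $x$; it has degree $-2$ for $\h+Z$. If $\sigma'\in\cS$ agrees with $\sigma$ on $\fa$, then \eqref{E:slice} shows that $\sigma'-\sigma$ has degree $\ge0$ for both $\h$ and $\h+Z$.

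By Lemma \ref{L:ex}, the $(\fa,x)$-coefficient of $K(\xi)$ is therefore the coefficient of $\xi'$ for $D=\h+Z$ and $A=\f+\sigma$. By \eqref{E:mod}, the number of blocks of $A$ of size $k$ is $\operatorname{rank}A^{k-1}=\operatorname{rank}x$. We apply Lemma \ref{L:rem} in two cases.

First, let $P_0$ be the parabolic with Levi factor $\GL_k^{b/2}$. Choose $(Z,x)$ so that the coefficient is the Whittaker coefficient of the constant term along $P_0$. Then $x$ has rank $(k-1)b$, and all blocks of $A$ have size $k$. So this coefficient of $K(\xi)$ is a nonzero factorizable functional of $\xi$.

Second, let $\V=W\otimes J\oplus V$, and let $(x,Z)$ be its standard pair. On $J\otimes J$, the element $A$ has $k-2$ blocks of size $k$ and one block of size $1$. The latter is isometric to $J_1$, by Witt's theorem. So $\X_2=V\otimes J\oplus W$, and for matching $\xi,\xi''$,
\begin{equation}\label{E:transpose}
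K(\xi)^{U_\V}(g,h)=K(\Lambda_E\xi'')(h,g),\qquad g\in G(W)(\A),\ h\in G(V)(\A).
\end{equation}
The right side runs over all of $\cK(V,W)$.

\emph{Step 2: Hecke eigenvalues.} We compute the $(U,\psi_U)$-coinvariants of the representation \eqref{E:IQ} of $G(\V\otimes J)$. Every flag $\V\otimes J=\X^0\supset\dots\supset\X^k=0$ is $U$-conjugate to an $\h$-stable one. An $\h$-stable flag contributes exactly when $\f\X^i\subset\X^{i+1}$ for all $i$. In that case $\operatorname{im}\f^i\subset\X^i\subset\ker\f^{k-i}=\operatorname{im}\f^{i-1}$. Hence
\[
\X^i=\operatorname{im}\f^i\oplus Y_i\otimes e_{l-i+1}\qquad(1\le i\le k-1),
\]
where $(Y_i)$ is a self-dual flag in $\V$ with $\dim Y_i=ib$.

These flags form one orbit of $G(\V)$. So the coinvariants are the representation \eqref{E:IQ} of $G(\V)$ for characters $\chi_i^{\pm1}|\cdot|^{c_i}$, with real $c_i$ independent of $\chi$. For generic $\chi$, the representation $I_Q(\chi)$ is unchanged when one $\chi_i$ is inverted. This forces $c_i=0$. Thus $\Theta'$ has the same Hecke eigenvalues as $\Theta(\V)$ at almost all places.

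\emph{Step 3: the closure of $\Theta'$ contains $\Theta(\V)$.} Apply Proposition \ref{P:ct}(ii), where only $L=0$ occurs. The constant term of $\Theta'$ along $N(Y)$ vanishes unless $k$ divides $\dim Y$. It has the same central character as the constant term of $\Theta(\V)$. These exponents are negative, so $\Theta'\subset L^2$: the proof of Langlands' criterion \cite[I.2.12, I.4.11]{MW2} needs only this and uniform moderate growth. Let $\mathcal H$ be the space of smooth vectors in the closure of $\Theta'$. The properties just listed, and the Hecke eigenvalues, persist on $\mathcal H+\Theta(\V)$.

Consider a cuspidal datum of a function in $\mathcal H+\Theta(\V)$. Its general linear blocks have sizes divisible by $k$. The unramified exponents of one block lie in an open interval of length $1$, centred at its central exponent. Such an interval contains at most $k+1$ exponents of $\Theta(\V)$. So every block has size $k$, and the $i$-th block has central exponent $-\lambda_i$. Its Satake parameters are then those of $\tau|\det|^{-\lambda_i}$. By strong multiplicity one, the datum has the form in Lemma \ref{L:mult}.

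In particular, the constant term along $P_0$ takes values in $\Ind(\otimes_i\tau|\det|^{-\lambda_i})$. The unique irreducible submodule of this representation is the image of $\Theta(\V)$. By Step 1, this constant term is nonzero on $\Theta'$. So some $\xi'\in\Theta'$ and some nonzero $\xi\in\Theta(\V)$ have the same constant term along $P_0$. Their difference is orthogonal to the pseudo-Eisenstein series from $P_0$, hence to $\Theta(\V)$.

Thus $\mathcal H$ is not orthogonal to $\Theta(\V)$, and there is an embedding $\iota:\Theta(\V)\to\mathcal H$. For a suitable scalar $\alpha$, the image of $\iota-\alpha$ has zero constant term along $P_0$. By Lemma \ref{L:mult} it has no other cuspidal datum either. So $\iota=\alpha$, and $\Theta(\V)\subset\mathcal H$.

\emph{Step 4: conclusion.} Convolution by a test function turns convergence in $L^2$ into locally uniform convergence. So Step 3 and \eqref{E:transpose} show that $\cK(W,V)$ lies in the locally uniform closure of $\cK(V,W)$, for every pair. For the pair $(\V,0)$, this says that $\Theta'$ lies in the closure of $\cK(0,\V)=\Theta(\V)$. By admissibility, the $K$-isotypic components of any element of $\Theta'$ lie in $\Theta(\V)$. Hence $\Theta'\subset\Theta(\V)$, and equality holds by \S\ref{SS:aut}.

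The first coefficient in Step 1 is nonzero and factorizable on the irreducible representation $\Theta(\V)$. Its pullback by $K$ is also factorizable. So $K$ is factorizable. This proves (i), and (ii) now follows from \eqref{E:transpose}.
\end{proof}

Comparing Siegel constant terms in (i), we obtain
\begin{equation}\label{E:delta}
\Delta'_j=\Delta_j .
\end{equation}

\subsection{\bf The tower property.}
Part (i) below is the tower property, cf.\ \cite{G1}.

\begin{Prop}\label{P:tower}
{\rm(i)} If $\theta_j(\pi)=0$ for $j<c$, then $\theta_c(\pi)$ is cuspidal.

{\rm(ii)} If $\pi_v$ is generic at a place where $\tau_v$ is unramified, then $\theta_j(\pi)=0$ for $j<0$.
\end{Prop}
\begin{proof}
(i) By Theorem \ref{T:sym}, we may apply Proposition \ref{P:ct} to $(V_c,W)$. The terms with a given image $X\ne0$ are $N(X)(\A)$-invariant, so they are orthogonal to cusp forms. The term $L=0$ gives a lower lift.

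(ii) Suppose that $\theta_j(\pi)\ne0$. Apply Lemma \ref{L:van} to the pair $(W,V_j)$ and a Whittaker functional of $\pi_v$. We get a point of $\cS$ whose coordinate $x$ is a regular element. Then $\operatorname{rank}x^k\ge m-k-1$. On the other hand, $x^k=\pm TT^*$ has rank at most $\dim V_j\le m-2k$.
\end{proof}

\section{\bf The Doubling See-Saw}

\subsection{\bf The doubled space.}
Put $\W=W^-\otimes J_{2k-1}\oplus W$. It is split of dimension $2km$. Given $\varphi_1,\varphi_2\in\pi$ and a function $\phi$ of moderate growth on $[G(\W)]$, set
\[
\cZ(\phi)=\int_{[G(W)]^2}\phi^{U_\W}(g_2,g_1)\,\overline{\varphi_1(g_1)}\,\varphi_2(g_2)\,dg_1\,dg_2 .
\]
The doubling integral of \cite{CFGK} is $Z(s,\Phi_s,\varphi_1,\varphi_2)=\cZ(E(\Phi_s))$.

In this section and the next, $c$ is even with $|c|<m$, and $\V$ is split of dimension $k(m+c)$. We work with the pair $(\V,\W)$ and with $\Theta=\Theta(\V\otimes J\oplus\W)$. If $V_c$ exists, we write $\V=W\otimes J\oplus V_c$ and $H=G(V_c)$.

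\subsection{\bf An identity of kernels.}
Let $\Omega(\xi)(g;g_2,g_1)$ be the $U_\W$-coefficient of $K(\xi)(g,\cdot)$. The following proposition replaces the multiplicativity of theta series.

\begin{Prop}\label{P:seesaw}
If $V_c$ does not exist, then $\Omega=0$. Otherwise there is a Fourier coefficient $\ell$ of $\Theta$, equivariant for $(U_\V,\psi_{U_\V})$, such that for matching $\xi,\xi'$,
\[
\Omega(\xi)(g;g_2,g_1)=\sum_{\gamma\in U_\V H(F)\backslash G(\V)(F)}\ell\big((\gamma g;g_2,g_1)\xi'\big).
\]
For each $\xi'$ there is $\xi_1\in\Theta(\V)$ such that
\begin{equation}\label{E:ell}
\ell\big(((g_2,h);g_2,g_1)\xi'\big)=K(\xi_1)(g_1,h)
\end{equation}
for all $g_1,g_2\in G(W)(\A)$ and $h\in H(\A)$. Every $\xi_1$ occurs, and $\xi'$ can be constructed from it place by place.
\end{Prop}
\begin{proof}
\emph{Step 1.} Apply Lemma \ref{L:ex} with $D_0=\h$ and $D_1=\h+(\frac12+\eta)\h_\W$, for small $\eta>0$. Take $\fa=\fu_\W$, and let $\sigma$ have the single component $y=\f_\W$. The restriction of $T$ to the $2j$-eigenspace of $\h_\W$ has $D_1$-degree $k-2-(1+2\eta)j$. This is below $-1$ only for $j=k-1$. So the hypotheses hold with $\fb=\Hom(W\otimes e_{k-1},\V)$. Thus $\Omega$ is a sum over maps $\beta:W\to\V$.

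\emph{Step 2.} Suppose that a point of $\cS$ agrees with $\sigma+\beta$ on $\n_1$. Then $y-\f_\W$ has nonnegative $\h_\W$-weights, and $T(w\otimes e_{k-1})=\beta w$. From $xT=-Ty$ and $T^*T=(-1)^ly^k$ we get
\begin{equation}\label{E:gram}
(x^i\beta w,x^j\beta w')=(w\otimes e_{l-i},w'\otimes e_{l-j})\qquad(i+j\le k-2),
\end{equation}
where the right side is computed in $W\otimes J$.

Put $\V_0=\V$ and $\beta_0=\beta$. We now expand repeatedly. For $i<l$, suppose that we have reached a nonzero term indexed by a map $\beta_i:W\to\V_i$, which is induced by $x^i\beta$. By Lemma \ref{L:van} and \eqref{E:gram}, $\beta_i$ is injective with isotropic image $Y_i$. The group $N(Y_i)\subset G(\V_i)$ fixes the character of this term, and we expand along it. By Lemma \ref{L:van}, only characters given by elements $x$ as above contribute. By \eqref{E:gram}, they are trivial on the subgroup that acts trivially on $Y_i^\perp$. So they are indexed by maps $\beta_{i+1}:W\to\V_{i+1}=Y_i^\perp/Y_i$, induced by $x^{i+1}\beta$.

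The last map $\beta_l$ is an isometric embedding. If $V_c$ does not exist, there is no such map. Otherwise, Witt's theorem shows that at each stage the possible $\beta_i$ form one orbit of $G(\V_i)(F)$. So all terms are translates of the term $\ell$ given by $\beta w=w\otimes e_l$ and the character $\psi_{U_\V}$. Its stabilizer is $U_\V H$.

\emph{Step 3.} Define $\sigma_*\in\cS$ by $x=\f_\V$, $y=\f_\W$ and
\[
T_*(w\otimes e_j)=(-1)^{j+1}w\otimes e_{j-k/2}\qquad(1\le j\le k-1),
\]
with $T_*=0$ on the other eigenspaces of $\h_\W$. The equations \eqref{E:slice} are immediate. Apply Lemma \ref{L:ex} to $\sigma_*$, with $\fa=\fu_\V+\fu_\W$ and $\fb=0$, going from $D_1$ to $D_2=\h+\h_\V+\h_\W$. The initial coefficient is $\ell$.

The element $\sigma_*$ has $D_2$-degree $-2$. Its components of $D_1$-degree below $-1$ are $y$ and $\beta$, and these commute with $\fu_\V$. This gives \eqref{E:adapt}.

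For \eqref{E:star}, take a point of $\cS$ such that $x-\f_\V$ and $y-\f_\W$ have nonnegative weights and $T=T_*$ on $W\otimes e_{k-1}$. By $xT=-Ty$ and descending induction on $j$, the map $T-T_*$ has $D_2$-degree $\ge0$ on $W\otimes e_j$ for $j\ge1$. On the other eigenspaces this is automatic. The same bound for the $x_p$ follows from \eqref{E:slice}. So the difference from $\sigma_*$ has $D_2$-degree $\ge0$ and $D_1$-degree $>-1$, as required.

Finally, $A=\f+\sigma_*$ preserves
\[
\X_1=W\otimes(J\otimes J\oplus J_{2k-1}^-)\qquad\text{and}\qquad\X_2=V_c\otimes J\oplus W .
\]
The space in parentheses has dimension $k^2$. By \eqref{E:mod}, it is generated under $A$ by $k$ vectors, namely the $[e_i]$ and $e_{k-1}$. So all blocks of $A$ on $\X_1$ have size $k$. By Lemma \ref{L:rem}, the left side of \eqref{E:ell} is independent of $g_2$ and runs over $\cK(V_c,W)$. Theorem \ref{T:sym} finishes the proof.
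\end{proof}

\subsection{\bf The inner product.}
Put $\Psi_\xi(g)=\cZ(K(\xi)(g,\cdot))$ for $g\in[G(\V)]$. By Proposition \ref{P:seesaw}, $\Psi_\xi=0$ if $\theta_c(\pi)=0$.

\begin{Prop}\label{P:inner}
Suppose that $\theta_c(\pi)$ is cuspidal. Then $\Psi_\xi$ is integrable against every function of moderate growth. The integral $\int\Psi_\xi\,\overline{\xi_2}$ defines a continuous functional $\mathcal I$ on $\Theta\widehat\otimes\Theta(\V)$. For $\xi_1,\xi_2\in\Theta(\V)$ there is $\mathbf w\in\Theta\widehat\otimes\Theta(\V)$, independent of $\pi$, $\varphi_1$ and $\varphi_2$, such that
\[
\mathcal I(\mathbf w)=\langle\theta(\xi_1,\varphi_1),\theta(\xi_2,\varphi_2)\rangle .
\]
It is constructed place by place.
\end{Prop}
\begin{proof}
Let $M\subset G(\V)$ be the centralizer of $\h_\V$. The function $g\mapsto\ell(g\xi')$ has uniform moderate growth. It transforms by characters under $U_\V$ and under the root space dual to $\fb$. Integration by parts shows that, for $g\in M(\A)$, it decreases rapidly in the pair $(g^{-1}\beta,\,g^{-1}\f_\V g)$. The restriction of $g^{-1}$ to $W\otimes J$ is polynomial in this pair, and $g\mapsto g^{-1}|_{W\otimes J}$ is a closed embedding of $H\backslash M$. So we have rapid decay modulo $U_\V H$. For the same reason, at a place where all data are unramified, the function is supported on $U_\V H\cdot K_v$, with $K_v$ hyperspecial.

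After integration against $\overline{\varphi_1}$, the function is cuspidal in $h\in[H]$ by \eqref{E:ell}. It therefore decreases rapidly in $h$, with constants polynomial in the other variables. Together, the two estimates give absolute convergence and continuity.

Unfold the sum in Proposition \ref{P:seesaw}, and replace $g$ by $(g_2,1)g$. This gives
\begin{equation}\label{E:unfold}
\mathcal I(\xi\otimes\overline{\xi_2})=\int_{U_\V H(\A)\backslash G(\V)(\A)}\mathcal B\big(g(\xi'\otimes\overline{\xi_2})\big)\,dg .
\end{equation}
Here $\mathcal B(\xi'\otimes\overline{\xi_2})=\langle\theta(\xi_1,\varphi_1),\theta(\xi_2,\varphi_2)\rangle$, with $\xi_1$ as in \eqref{E:ell}.

It remains to write a given value of $\mathcal B$ as such an integral. By the statement on supports, we may integrate over $F_S$ only, for a finite set $S$. Let
\[
G(\V)=G_0\supset G_1\supset\dots\supset G_{l+1}=U_\V H,
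\]
where $G_{i+1}$ is the stabilizer of $\beta_i$ in $G_i$. Let $\mathcal B_i$ be the integral of $\mathcal B$ over $(G_{l+1}\backslash G_i)(F_S)$.

Write a given vector as $\mathbf w=\sum_j\alpha_j*\mathbf w_j$, with test functions $\alpha_j$ on $G_i(F_S)$. Then
\[
\mathcal B_{i+1}(\mathbf w)=\sum_j\int_{(G_{i+1}\backslash G_i)(F_S)}\bar\alpha_j(g)\,\mathcal B_{i+1}(g\mathbf w_j)\,dg,
\]
where $\bar\alpha_j$ is the push-forward of $\alpha_j$. The quotient is the orbit of $\beta_i$, which is locally closed in $\Hom(W,\V_i)$. Extend $\bar\alpha_j$ to a test function on this vector space, and let $\phi_j$ be its inverse Fourier transform on the dual root space. Let $\phi_j$ act on the first tensor factor. This multiplies $\mathcal B_{i+1}(g\mathbf w_j)$ by $\bar\alpha_j(g)$. So $\mathcal B_{i+1}(\mathbf w)=\mathcal B_i(\sum_j\phi_j*\mathbf w_j)$.

Repeat this for $i=l,\dots,0$. Then undo the matching of Step 1, whose proof applies equally to the completed tensor product. No step involves $\pi$.
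\end{proof}

\section{\bf The Section $F_s$}

\subsection{\bf Definition.}
Put $n=(m+c)/2$, $r=kn$ and $b'=m-c\ge2$. Fix a maximal isotropic $Y\subset\V$, and an injection $L:Y\to\W$ with isotropic image $X$. For $f_s\in\Ind_{P(Y)}^{G(\V)}(\Delta_n|\det|^s)$, set
\[
F_s(\xi,f)(g')=\int_{N(Y)(\A)\backslash G(\V)(\A)}\ell_L((g,g')\xi)\,f_s(g)\,dg .
\]
Use the Iwasawa decomposition and Proposition \ref{P:ct}(iii). On the Levi factor of $P(X)$, this is an average over the maximal compact subgroup of integrals
\begin{equation}\label{E:GJ}
\delta_X^{1/2}(a')\,|\det a'|^s\int_{\GL_r(\A)}\Lambda_E(d(a)\xi'')(g')\,\phi(a'a)\,|\det a|^{s+b'/2-lr}\,da,\qquad\phi\in\Delta_n .
\end{equation}
The first factor of the integrand has moderate growth and decreases rapidly in the entries of $a$. So for $\operatorname{Re}s\gg0$ the integral converges absolutely, and $F_s$ lies in
\[
\mathcal J(s)=\Ind_{P(X)}^{G(\W)}\big(\Delta_n|\det|^s\otimes\Theta_{b'}\big).
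\]

\subsection{\bf An estimate.}
General bounds for $(k,r)$-functions are given in \cite{K}. We need the precise exponent along $d(a)$. Let $\Xi$ be the Harish-Chandra function of $\GL_r(F_v)$, and let $\|a\|$ be the largest absolute value of an entry of $a$.

\begin{Lem}\label{L:est}
For every $v$ and $N$ there is a continuous seminorm $p$ on $\Delta_{r,v}$ such that
\[
|\lambda_v(d(a)u)|\le p(u)\,\Xi(a)\,|\det a|^{lr+1/2-\vartheta}\,(1+\|a\|)^{-N}.
\]
\end{Lem}
\begin{proof}
The block in position $(k-1,k)$ acts on $\lambda_v(d(a)\,\cdot\,)$ by $B\mapsto\psi(\tr Ba)$. This gives bounded support or rapid decay in $\|a\|$. So we may ignore powers of $1+\|a\|$.

Let $Q\subset\GL_{kr}$ be the group of block lower triangular matrices whose last diagonal block is $1$. Its Lie algebra is complementary to that of the group under which $\lambda_v$ is equivariant by (S1). On it, $\operatorname{Ad}d(a)^{-1}$ is polynomial in $a$.

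If $v$ is finite and $\|a\|$ is bounded, then $d(a)u$ is fixed by an open compact subgroup of $Q$ that does not depend on $a$. Averaging $\lambda_v$ over this subgroup gives a smooth functional. So $\lambda_v(d(a)u)$ is a matrix coefficient.

If $v$ is archimedean, write the Dirac measure of $Q$ as $\sum\alpha_i*X_i$. Here the $X_i$ lie in the enveloping algebra, and the $\alpha_i$ are compactly supported and as differentiable as we like. Then
\[
\lambda_v(d(a)u)=\sum_i(\lambda_v\circ\alpha_i)\big(d(a)\,(\operatorname{Ad}d(a)^{-1}X_i)\,u\big),
\]
and the vectors $\lambda_v\circ\alpha_i$ are as differentiable as we like.

The Langlands exponents of $\Delta_{r,v}$ are less than $\frac{r-1}2+\vartheta$ in absolute value. For bounded $a$, its matrix coefficients at $d(a)$ are therefore bounded by a constant times
\[
\Xi(a)\,|\det a|^{(k-1)r/2-(r-1)/2-\vartheta}.
\]
This is the stated bound.
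\end{proof}

\begin{Prop}\label{P:F}
The map $F_s$ extends holomorphically to a half-plane containing $s=n/2$. For each $s$ in this half-plane, it is a continuous factorizable surjection $\Theta\widehat\otimes\Ind(\Delta_n|\det|^s)\to\mathcal J(s)$.
\end{Prop}
\begin{proof}
Pair $F_s$ with a vector $f'$ in the contragredient of $\mathcal J(s)$. This replaces $\phi$ in \eqref{E:GJ} by a matrix coefficient of $\Delta_n$. Put
\[
\kappa=\operatorname{Re}s-\tfrac n2+\tfrac{b'}2+1-2\vartheta .
\]
By Lemma \ref{L:est}, each local integrand is at most a constant times $\Xi(a)^2|\det a|^\kappa(1+\|a\|)^{-N}$. This is integrable if $\kappa>0$.

At an unramified place, (S2) and the Satake isomorphism show that $\lambda_v(d(a)u^0)|\det a|^{-lr-1/2}$ is a convolution of $k$ functions. These are $\mathbf 1_{M_r(\mathcal O_v)}\,\chi(\det)\,|\det|^{(r-1)/2}$, where $\chi$ runs over the Satake parameter of $\tau_v$. Replacing all characters by their absolute values, we see that the integral of the absolute value is $1+O(q_v^{-\kappa})$.

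So the global integral converges absolutely for $\kappa>1$. This includes $s=n/2$, since $b'\ge2$ and $2\vartheta<1$. By the Banach--Steinhaus theorem, the bounds are continuous in $\xi$. The continued map is $G(\W)(\A)$-equivariant, so by \cite{DM} its values are smooth holomorphic sections. It is factorizable because $\ell_L$ is.

Suppose that $f'$ annihilates the image. Varying $f$ removes the average over the maximal compact subgroup of $G(\V)(\A)$. What remains is an absolutely convergent integral over the orbit of $L$ in $\Hom(Y,\W)(\A)$. Convolve the vector $\xi'$ from the proof of Proposition \ref{P:ct} along the dual root space. This multiplies the integrand by an arbitrary Schwartz function on $\Hom(Y,\W)(\A)$. So the integrand vanishes identically. As $\Lambda_E$ is onto, $f'=0$. The image is thus dense, and \S\ref{SS:aut} applies.
\end{proof}

\subsection{\bf Non-Siegel Eisenstein series.}

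\begin{Prop}\label{P:nonSiegel}
If $\theta_c(\pi)$ is cuspidal or zero, then
\[
\int_{[G(\V)]}\Psi_\xi(g)\,E(f_s)(g)\,dg=\cZ\big(E(F_s(\xi,f))\big).
\]
\end{Prop}
\begin{proof}
Choose a place $v$ at which all data are unramified. Let $t_0$ be one Satake eigenvalue of $\tau_v|\det|^{(b'+1)/2}$. Let $z$ be the element of the spherical Hecke algebra of $G(\V)(F_v)$ with Satake transform
\[
\prod_{i=1}^r(t_i+t_i^{-1}-t_0-t_0^{-1}).
\]
If $L'$ is not injective, then $\ell_{L'}$ transforms under $\GL(\ker L')$ by $\Delta_j|\det|^{(b'+j)/2}$, by Proposition \ref{P:ct}(ii) and \eqref{E:delta}. The Satake parameter of this representation contains $t_0$. Hence $\ell_{L'}((g,g')z\xi)=0$ for all $g$ and $g'$.

Let $\operatorname{Re}s\gg0$, replace $\xi$ by $z\xi$, and unfold $E(f_s)$. Only injective maps with isotropic image remain in the constant term. Their images form one $G(\W)(F)$-orbit, and $\GL(Y)(F)$ acts simply transitively on the maps with image $X$. This gives the identity for $z\xi$. The interchanges are justified by absolute convergence. Indeed, with absolute values, \eqref{E:GJ} is a function of moderate growth on the Levi factor with a large central exponent, so its Eisenstein series converges.

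Passing from $\xi$ to $z\xi$ multiplies both sides by the eigenvalue of $z$ on $f_s$. This is a nonzero function of $s$, because every Satake eigenvalue of $\Delta_n|\det|^s$ varies with $s$. So the identity holds for $\xi$.
\end{proof}

\section{\bf The First and Second Term Identities}

\subsection{\bf The representation $R$.}\label{SS:R}
Let $n'=b'/2=(m-c)/2$. Let $f$ be a standard section of
\[
\Ind^{G(\W)}\big(\Delta_n|\det|^{n/2+t_1}\otimes\Delta_{n'}|\det|^{n'/2+t_2}\big).
\]
Take the residue at $t_2=0$ of the Eisenstein series in the second block. This gives a standard section $\bar f$ of $\mathcal J(n/2+t_1)$, and every standard section arises in this way.

Let $M(t_2)$ be the intertwining operator which changes the sign of the second exponent. Let $\varrho$ be the residue map in (S3). Then
\begin{equation}\label{E:Phi}
\Phi^f_{c/2+t}=\varrho\big(-t\,M(-t)f\big)\in I(c/2+t)
\end{equation}
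is holomorphic near $t=0$. We define $R$ to be the set of values $\Phi^f_{c/2}$.

Up to a scalar function which is holomorphic and nonzero at $t=0$, the map \eqref{E:Phi} is a product of absolutely convergent local intertwining integrals. So $R=\otimes_vR_v$. Sections supported in the open cell show that $R_v\ne0$. At an unramified place, $R_v$ contains the spherical vector.

\subsection{\bf Main identity.}
Put $\Phi_s=\Phi_s^f$ if $c>0$, and $\Phi_s=\frac12\Phi^f_s$ if $c\le0$.

\begin{Thm}\label{T:SW}
Suppose that $\theta_j(\pi)=0$ for $j<c$. Let $f'_s\in\mathcal J(s)$ be a holomorphic section which agrees with $\bar f$ at $s=n/2$. Then $\cZ(E(f'_s))$ has at most a simple pole at $n/2$, the function $\cZ(E(\Phi_s))$ is holomorphic at $c/2$, and
\[
\Res_{s=n/2}\cZ(E(f'_s))=\Val_{s=c/2}\cZ(E(\Phi_s)).
\]
\end{Thm}
\begin{proof}
Let $\mathcal E(t_1,t_2)$ be the Eisenstein series of $f$. Near the origin, its singularities lie on the lines $t_1=0$, $t_2=0$ and $t_1=\pm t_2$. The order along each line can be computed far out on that line. There, after a functional equation, $\mathcal E$ is a convergent Eisenstein series formed from an Eisenstein series of relative rank one. Using \S\ref{SS:res} and (S3), we find the following.
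\begin{itemize}
\item Along $t_2=0$ the pole is simple, with residue $B(t_1)=E(\bar f_{n/2+t_1})$.
\item Along $t_1=0$ the pole is simple. The residue $B'(t_2)$ is an Eisenstein series induced from $\Delta_{n'}|\det|^{n'/2+t_2}\otimes\Theta_{2n}$, with a meromorphic section.
\item Along $t_1+t_2=0$ the pole is simple, and $t_2$ times the residue is $E(\Phi^f_{c/2+t_1})$.
\item Along $t_1=t_2$ the series is holomorphic, and it vanishes if $c\le0$.
\end{itemize}
So $\mathcal P=t_1t_2(t_1+t_2)\,\mathcal E$ is holomorphic at the origin, and
\[
\mathcal P(t,0)=t^2B(t),\qquad\mathcal P(0,t)=t^2B'(t),\qquad\mathcal P(t,-t)=t\,E(\Phi^f_{c/2+t}).
\]

Let $c\le0$. Then $\mathcal P=(t_1-t_2)\mathcal Q$ with $\mathcal Q$ holomorphic. So $tB(t)=\mathcal Q(t,0)$ and $E(\Phi^f_{c/2+t})=2\mathcal Q(t,-t)$. Setting $t=0$ gives the first term identity.

Let $c>0$. Then $\theta_{-c}(\pi)=0$, so the functions $\Psi_\xi$ attached to $-c$ vanish. Apply Propositions \ref{P:F} and \ref{P:nonSiegel} with $-c$ in place of $c$. They show that $\cZ$ kills every Eisenstein series induced from $\Delta_{n'}|\det|^s\otimes\Theta_{2n}$, first for $\operatorname{Re}s\gg0$ and then identically. Hence $\cZ(B')=0$, and $\cZ(\mathcal P)=t_1\mathcal Q$ with $\mathcal Q$ holomorphic. Now $t\,\cZ(B(t))=\mathcal Q(t,0)$ and $\cZ(E(\Phi^f_{c/2+t}))=\mathcal Q(t,-t)$. Setting $t=0$ gives the second term identity.

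This proves the theorem for standard sections. In particular, $\cZ\circ E$ has at most a simple pole on all of them. So its residue depends only on the value of the section at $n/2$.
\end{proof}

\section{\bf Rallis Inner Product Formula}

\subsection{\bf Local zeta integrals and $L$-factors.}\label{SS:local}
Let $W$ be split. By \cite{CFGK,CFGoK,CFK}, for pure tensors which are spherical outside $S$,
\begin{equation}\label{E:euler}
Z(s,\Phi_s,\varphi_1,\varphi_2)=\frac{L^S(s+\frac12,\pi\times\tau)}{d^S(s)}\prod_{v\in S}Z_v(s,\Phi_{v,s},\varphi_{1,v},\varphi_{2,v}).
\end{equation}
Here
\[
d^S(s)=\prod_{j=1}^{m/2}L^S(2s+2j,\tau,\wedge^2)\,L^S(2s+2j-1,\tau,\mathrm{Sym}^2),
\]
with the extra factor $L^S(s+\frac{m+1}2,\tau)$ if $\epsilon=-1$. The $Z_v$ are meromorphic and continuous in the data. The data can be chosen so that $Z_v$ does not vanish at a given point. For $\epsilon=1$ these references treat $\mathrm{SO}(W)$. The version for $\mathrm O(W)$ follows by restricting to the identity components and summing over the two classes of Siegel parabolic subgroups.

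Let $c\ge0$. Then $d^S(c/2)$ is finite and nonzero. Let $e_v\ge0$ be the largest order of a pole of $Z_v$ at $c/2$, for holomorphic sections. Put
\[
Z_v^*=\lim_{s\to c/2}(s-\tfrac c2)^{e_v}Z_v,\qquad L(s+\tfrac12,\pi\times\tau)=L^S(s+\tfrac12,\pi\times\tau)\prod_{v\in S}(s-\tfrac c2)^{-e_v}.
\]
The form $Z_v^*$ depends only on the value of the section at $c/2$. We use $L$ only through its order at $\frac{c+1}2$.

By \eqref{E:euler}, this order is the least order of a global integral with data unramified outside $S$. The order of the pole of the Eisenstein series is bounded. So the $e_v$ are finite, and the order of $L$ is independent of $S$ once $S$ is large. We take $S$ large in this sense. Then $Z_v^*$ is nonzero on spherical data for $v\notin S$. If $c=0$, the Eisenstein series is holomorphic at $0$, so $L$ is holomorphic at $\frac12$.

\subsection{\bf Rallis inner product.}
We prove Theorem \ref{T:rallis}. The existence of $V_c$ implies $c>-m$. The lift is cuspidal by Proposition \ref{P:tower}.

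Let $\mathbf w\in\Theta\widehat\otimes\Theta(\V)$. Lift it, through the residue map, to $\widetilde{\mathbf w}\in\Theta\widehat\otimes\Ind(\Delta_n|\det|^{n/2})$. Choose $f$ with $\bar f_{n/2}=F_{n/2}(\widetilde{\mathbf w})$, and let $\Phi_s$ be the associated section. Take residues at $s=n/2$ in Proposition \ref{P:nonSiegel}. By Proposition \ref{P:F} and Theorem \ref{T:SW},
\begin{equation}\label{E:final}
\mathcal I(\mathbf w)=\Val_{s=c/2}Z(s,\Phi_s,\varphi_1,\varphi_2).
\end{equation}
With $\mathbf w$ as in Proposition \ref{P:inner}, this is (i). None of the choices involves $\pi$.

Each step in the passage
\[
(\xi_1,\xi_2)\mapsto\mathbf w\mapsto\widetilde{\mathbf w}\mapsto F_{n/2}(\widetilde{\mathbf w})\mapsto f\mapsto\Phi_s
\]
is a matching, a local convolution, a factorizable map, or the choice of a preimage under a factorizable surjection. Outside a fixed finite set of places, each step takes spherical vectors to spherical vectors. So $\Phi_s=C_S(s)\otimes_v\Phi_{v,s}$, with $C_S$ and $\Phi_{v,s}$ as in the statement. Now (ii) follows from \eqref{E:euler}.\qed

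\subsection{\bf Nonvanishing of theta lifts.}
We prove Theorem \ref{T:non}. If $L(s,\pi\times\tau)$ is holomorphic at $\frac{c+1}2$, then every global integral is holomorphic at $c/2$. Its value there depends only on $\Phi_{c/2}$, and equals
\[
d^S(c/2)^{-1}\,L\big(\tfrac{c+1}2,\pi\times\tau\big)\prod_{v\in S}Z_v^* .
\]
If $\theta_c(\pi)\ne0$, this value is nonzero for some element of $R$, by Theorem \ref{T:rallis}. So (a) and (b) hold.

Conversely, (a) and (b) give an element of $R$ for which the value is nonzero. By the surjectivity in Proposition \ref{P:F}, this element arises from some $\mathbf w$. Then $\mathcal I(\mathbf w)\ne0$ by \eqref{E:final}. So some $\Psi_\xi$ is nonzero, and $\theta_c(\pi)\ne0$. This proves (i).

In (ii), we have $R_v=I_v(0)$ for $v\in S$, and $R_v$ contains the spherical vector for $v\notin S$. Choose data at the places in $S$ for which no $Z_v$ vanishes at $0$. By \eqref{E:euler}, the global integral is nonzero at $0$. We conclude as before.\qed

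\end{document}
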